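\documentclass[a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\hf}{\tfrac12}
\newcommand{\Rc}{\check R}
\newcommand{\cP}{\mathcal P}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Two-loop conductance of the mirror model]
{An Izergin--Korepin procedure for the two-loop conductance of the Lorentz mirror model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the probability $T_L$ that a light ray crosses a slab of width $L$ in the Lorentz mirror model, at the integrable mirror density $8/9$. We write $T_L$ as a scalar product in the inhomogeneous Brauer loop model, find four conditions which fix this scalar product, and solve them by determinants. From the solution we prove that $2\pi L T_L-\log L-\log\log L$ converges. This establishes, at this density, the two-loop renormalization group law predicted for loop models with crossings by Nahum, Serna, Somoza and Ortu\~no.
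\end{abstract}

\maketitle

\section{Introduction}

The Lorentz mirror model \cite{rc} is a basic example of deterministic motion in a random medium. Independently at each vertex of $\mathbb Z^2$, one places a mirror along either diagonal with probability $p/2$ each, or no mirror with probability $1-p$. Light travels along the edges and turns at the mirrors. Keep only the slab $\{1,\dots,L\}\times\mathbb Z$, send in a ray along a horizontal edge on its right side, and let
\begin{align*}
T_L=\mathbb P(\text{the ray leaves through the left side}).
\end{align*}
The conductance $LT_L$ is the mean number of crossing rays among $L$ consecutive ones. Fick's law would require it to have a finite limit \cite{cl}.

Field theory predicts otherwise. Following \cite{mnr}, Jacobsen, Read and Saleur \cite{jrs} argued that loop models with crossings lie in the Goldstone phase of a sigma model. Nahum, Serna, Somoza and Ortu\~no \cite{nsso} identified the conductance $g$ with the stiffness of this sigma model, and arrived at the two-loop law
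\begin{align}
\frac{dg}{d\log L}=\frac1{2\pi}\Big(1+\frac1{2\pi g}+\cdots\Big),
\qquad
g\simeq\frac1{2\pi}\Big(\log\frac L{L_0}+\log\log\frac L{L_0}\Big).
\label{rg}
\end{align}
They tested it numerically on $L\times L$ cylinders. The first term of (\ref{rg}) says that the conductance diverges. The second term is a finer test of the theory: its coefficient is again universal, and without it the length $L_0$ cannot be defined. We know of no published proof of (\ref{rg}) at any density. The closest rigorous result known to us is the parity argument of Kozma and Sidoravicius \cite{ks}, by which a ray reaches distance $n$ with probability at least $1/(2n+1)$. Slab transmission has recently been studied numerically in \cite{gh}.

The purpose of this paper is to prove the two-loop law for the slab at $p=8/9$, where the mirror model is the integrable Brauer loop model \cite{mnr}.

\begin{theorem}
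Let $p=8/9$. There is a constant $C_0$ such that
\begin{align}
2\pi LT_L=\log L+\log\log L+C_0+O\big((\log L)^{-1/5}\big).
\label{main}
\end{align}
Moreover, there is a running coupling $x_L\to\infty$, given explicitly by determinants, for which
\begin{align}
2\pi LT_L=x_L+1+O(x_L^{-1/5}),
\qquad
L(x_{L+1}-x_L)=1+\frac1{x_L}+O(x_L^{-6/5}).
\label{flow}
\end{align}
\end{theorem}

We do not evaluate $C_0$, and our method says nothing about other densities.

Our starting point is Wheeler's procedure for scalar products \cite{whe}, which extends the work of Korepin \cite{kor} and Izergin \cite{ize}. One regards a scalar product as a polynomial in a single rapidity, sets this rapidity to a special value so that the lattice shrinks, and uses symmetry in the inhomogeneities to obtain enough interpolation points. Here the role of the Bethe vector is played by the ground state of the Brauer model on a strip. Its polynomiality was proved by Ponsaing and Zinn-Justin \cite{pzj}, building on \cite{dfzj}, and this is the one non-classical result that we use without proof. They also proposed computing the current between the two boundaries, as de Gier, Nienhuis and Ponsaing \cite{dgnp} had done by recursion for loops without crossings. The linear problem that we reach resembles the integral equations for the circular capacitor \cite{hut} and for the $O(N)$ sigma model in a field \cite{hn}, and our contour integrals are in the Wiener--Hopf tradition of those papers.

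The paper is arranged as follows. In \S2 we describe the Brauer model on a strip, and in \S3 we collect the properties of its ground state. In \S4 we define the scalar product, list conditions which determine it, and solve them. In \S5 we express $T_L$ and the flow of the coupling through a single energy. In \S6 we compute this energy to second order and prove the theorem.

\section{Brauer loop model on a strip}

\subsection{Spaces of link patterns}

A link pattern of size $L$ is a partial matching of the sites $1,\dots,L$. Unmatched sites are called {\it absorbed}, and represent strands which end on a boundary. Let $V_L$ be the span of the link patterns. For $1\le i<L$, the operator $\sigma_i$ swaps sites $i$ and $i+1$, while $e_i$ joins the strands at these sites and creates a new arch $(i,i+1)$. The operator $e_0$ makes site $1$, and its partner if there is one, absorbed. The operator $e_L$ does the same at site $L$. Closed loops and strands with no end at a site are erased with weight $1$.

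Let $V_L^\bullet$ be the span of the link patterns with one {\it marked} absorbed site. The same operators act on it. The mark follows its strand, and the result is zero if that strand is erased.

Finally, let $W_L=V_L\oplus V_L^\bullet$. All operators act on the two summands separately, except that
\begin{align*}
e_0(\pi,\mu)=(e_0\pi,\ e_0\mu+B\pi).
\end{align*}
Here $B\pi$ is $e_0\pi$ marked at site $1$, plus $e_0\pi$ marked at the former partner of site $1$ if there was one. Thus the second component records the strands which end on the left boundary. We still have $e_0^2=e_0$.

\subsection{$R$-matrix, $K$-matrices and exchange equations}

Define
\begin{align*}
\Rc_i(u)=\frac{2(1-u)+2u\,e_i+u(1-u)\sigma_i}{(1+u)(2-u)},
\qquad
K_j(u)=\frac{1-2u+4u\,e_j}{1+2u}\quad(j=0,L).
\end{align*}
Then $\Rc_i(u)\Rc_i(-u)=K_j(u)K_j(-u)=1$, $\Rc_i(1)=e_i$ and $K_j(\hf)=e_j$. The operator $\Rc_i(\hf)=\frac49+\frac49e_i+\frac19\sigma_i$ is one vertex of the mirror model at $p=8/9$. For a vector depending on $z=(z_1,\dots,z_L)$, with values in any of our three spaces, consider the system
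\begin{align}
\begin{aligned}
\Psi(\dots,z_{i+1},z_i,\dots)&=\Rc_i(z_i-z_{i+1})\Psi(z),\\
\Psi(-z_1,z_2,\dots)&=K_0(-z_1)\Psi(z),\\
\Psi(\dots,z_{L-1},-z_L)&=K_L(z_L)\Psi(z).
\end{aligned}
\label{kz}
\end{align}
The following is the main theorem of \cite{pzj} for identified boundaries, with $A=1$ and $\epsilon=s=0$ in their notation.

\smallskip
{\it The system (\ref{kz}) has a solution in $V_L$ whose components are polynomials of total degree at most $L(L-1)$, and are positive at $z=0$.}
\smallskip

Let $P_L(z)$ be this solution divided by the sum of its components. The sum is symmetric and even in each variable, since $\Rc_i$ and $K_j$ preserve it. Hence $P_L$ also solves (\ref{kz}).

\begin{lemma}\label{uniq}
Every rational solution of (\ref{kz}) in $V_L$ is a scalar multiple of $P_L$. The only rational solution in $V_L^\bullet$ is zero.
\end{lemma}

\begin{proof}
Move $z_1$ to the right end, reflect it, move it back and reflect it again. This gives $\Psi=G(z)\Psi$. At $z=(\hf,0,\dots,0)$ every factor of $G$ is $\Rc_i(\hf)$, $e_0$ or $e_L$. So $G$ is stochastic on $V_L$ and substochastic on $V_L^\bullet$. One of its terms absorbs site $L$ and shifts the sites cyclically. Repeating this term $L$ times absorbs every site and destroys any mark. Therefore $\ker(G-1)$ has dimension $1$ on $V_L$ and $0$ on $V_L^\bullet$. For generic $z$ these dimensions cannot be larger.
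\end{proof}

\subsection{Reductions}\label{red}

Write $\frown$ for an arch on two adjacent sites, and $b$ for an unmarked absorbed site. Expanding the diagrams gives two identities:
\begin{align}
\Rc_{i+1}(u)\Rc_i(u+1)\,(\,\cdot\otimes\frown)&=(\frown\otimes\,\cdot\,),
\label{loc1}\\
\Rc_L(u-\hf)K_{L+1}(u)\Rc_L(u+\hf)\,(\xi\otimes b)&=(K_L(u)\xi)\otimes b.
\label{loc2}
\end{align}
In (\ref{loc1}) the dot is an arbitrary strand, which passes from site $i$ to site $i+2$.

Let $\Psi$ be a polynomial solution of (\ref{kz}). If $z_{i+1}=z_i+1$, then $\Psi$ lies in the image of $e_i$, so it contains the arch $(i,i+1)$. Likewise, site $1$ is absorbed when $z_1=\hf$, and the last site is absorbed when its rapidity is $-\hf$. By (\ref{loc1}) the arch can be moved to any position, so deleting it leaves a solution with two fewer sites. By (\ref{loc2}), deleting the last site at rapidity $-\hf$ leaves a solution with one fewer site.

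\section{Partition function $Z_L(z)$}

\subsection{Definition of $Z_L(z)$}

The polynomial solutions of (\ref{kz}) in $V_L$ are the vectors $ZP_L$, where $Z$ is a symmetric polynomial in $z_1^2,\dots,z_L^2$ divisible by the common denominator of $P_L$. These $Z$ form a principal ideal. Let $Z_L$ be a generator and put $\Psi_L=Z_LP_L$. By the theorem quoted above, $\deg Z_L\le L(L-1)$ and $Z_L(0)\ne0$.

\subsection{Conditions on $Z_L(z)$}

Recursions of the following kind appear in \cite{pzj}. We derive them in order to fix the normalization.

\begin{lemma}\label{Z}
The $Z_L$ can be normalized so that $Z_0=Z_1=1$ and the following hold.
\begin{enumerate}
\item[\bf 1.] $Z_{L+1}(z,\hf)=\prod_{j=1}^L(\frac94-z_j^2)\,Z_L(z)$.
\item[\bf 2.] $Z_{L+2}(z,y-\hf,y+\hf)=2(1-y^2)\prod_{j=1}^L\big((y+\frac32)^2-z_j^2\big)\big((y-\frac32)^2-z_j^2\big)\,Z_L(z)$.
\item[\bf 3.] $\Psi_{L+1}$ has degree $2L$ in each rapidity $v$. The coefficient of $v^{2L}$ is $(-1)^L\Psi_L(z)$, with the site of $v$ absorbed.
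\end{enumerate}
\end{lemma}

\begin{proof}
{\bf 1.} No $\Psi_L$ vanishes on a hyperplane $z_j=a\neq0$. Otherwise, by (\ref{kz}), it would vanish on every hyperplane $z_i=\pm a$, and could be divided by $\prod_i(z_i^2-a^2)$. By \S\ref{red}, we therefore have $\Psi_{L+1}(z,-\hf)=c(z)\Psi_L(z)\otimes b$ for a non-zero polynomial $c$, symmetric in the $z_j^2$. At $z_L=-\frac32$ the last site would be both absorbed and paired, so $c$ vanishes there. Hence $\prod_j(\frac94-z_j^2)$ divides $c$. By induction and the degree bound, $\deg Z_{L+1}=(L+1)L$ and the quotient is a constant. We normalize it to $1$.

{\bf 2.} By \S\ref{red}, the left side divided by $Z_L(z)$ is a polynomial of degree at most $4L+2$, even in each $z_j$. It vanishes at $z_j=y\pm\frac32$, where two arches would share a site. It vanishes at $y=\pm1$, where one end of the arch would be absorbed. This fixes it up to a constant, which we find by setting $y=0$ and using {\bf 1} twice.

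{\bf 3.} Identify $V_{L+1}$ with $V_L\oplus V_L^\bullet$, according to whether the site of $v$ is absorbed or paired. In the second case we mark its partner. Since $\Rc_i(\infty)=\sigma_i$, the leading coefficient in $v$ does not depend on the position of that site. Its $V_L^\bullet$ component therefore solves (\ref{kz}), and vanishes by lemma \ref{uniq}. The remaining component is then a polynomial solution in $V_L$, hence a multiple of $\Psi_L$. Comparing total degrees shows that the degree in $v$ is at most $2L$. By {\bf 1},
\begin{align*}
Z_{L+1}(\hf,\dots,\hf,v)=(\tfrac94-v^2)^LZ_L(\hf,\dots,\hf)\neq0,
\end{align*}
which gives the degree and the coefficient.
\end{proof}

\subsection{Strands ending on the left boundary}

We produce the marked strand by sending one rapidity to infinity. A related device is used in \cite{dzz}.

\begin{lemma}\label{mark}
There is a unique rational solution $\Theta_L=(P_L,\Lambda_L)$ of (\ref{kz}) in $W_L$ with first component $P_L$. The vector $Z_L\Lambda_L$ is a polynomial of degree at most $2L$ in each variable, and
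\begin{align}
\Theta_{L+1}(z,-\hf)=\Theta_L(z)\otimes b,
\qquad
\Theta_{L+2}(z,y-\hf,y+\hf)=\Theta_L(z)\,\otimes\frown.
\label{thred}
\end{align}
\end{lemma}

\begin{proof}
Uniqueness follows from lemma \ref{uniq}. Insert a site with rapidity $v$ after site $j$, for $0\le j\le L$. Let $\mu_j$ be the coefficient of $v^{-1}$, as $v\to\infty$, in the $V_L^\bullet$ component of $P_{L+1}$. By lemma \ref{Z}, $Z_L\mu_j$ is a polynomial of degree at most $2L$ in each variable.

Since $\Rc_i(u)=\sigma_i+2(1-e_i)/u+O(u^{-2})$, we have $\mu_j-\mu_{j-1}=2J_jP_L$, where $J_j$ acts as follows. If $j$ is absorbed, $J_j$ marks it and changes the sign. If $j$ is paired with $k$, then $J_j$ absorbs both sites and takes the marking of $k$ minus the marking of $j$. The paired terms cancel in the sum over $j$. Hence
\begin{align*}
\Lambda_L:=\hf\mu_0=\hf\mu_L+\Sigma P_L,
\end{align*}
where $\Sigma\pi$ is the sum of all markings of $\pi$. The vector $\mu_0$ satisfies the first and third equations of (\ref{kz}) in $V_L^\bullet$, and $\mu_L$ satisfies the second. As $\Sigma e_0=e_0\Sigma+B$, the pair $(P_L,\Lambda_L)$ satisfies all three in $W_L$.

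Finally, (\ref{thred}) follows from \S\ref{red} and uniqueness. The denominators do not vanish identically on these hyperplanes, by lemma \ref{Z}.
\end{proof}

\section{Scalar products $S_L(w,z)$}

\subsection{Definition of $S_L(w,z)$}

Take a pattern $\pi'$ of size $L$ and a pattern $\pi$ of size $L+1$. Glue them along the sites $1,\dots,L$, and follow the strand which starts from the free site $L+1$. If exactly one of the patterns is marked and this strand ends at the mark, set $\langle\pi',\pi\rangle=1$. Otherwise set $\langle\pi',\pi\rangle=0$. This defines a bilinear pairing of $W_L$ with $W_{L+1}$. Our scalar product is
\begin{align*}
S_L(w,z)=\big\langle\Theta_L(-z),\ \Theta_{L+1}(z,w)\big\rangle.
\end{align*}

\begin{lemma}\label{prob}
We have $S_L(\hf,0)=T_L$ and $0\le S_L(0,0)\le1$.
\end{lemma}

\begin{proof}
Cut the slab along a row of $L$ vertical edges. Almost surely there are blocks of $L$ rows of parallel mirrors on both sides of the cut. Such a block sends every strand to the boundary, so each half of the slab induces a link pattern.

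Start from $\Theta_{L+1}(0,-\hf)=\Theta_L(0)\otimes b$. Using (\ref{kz}), move the last rapidity to the left end, reflect it, move it back and reflect it again. Each factor is $\Rc_i(\hf)$, $e_0$ or $e_{L+1}$, so this adds two rows of the mirror model. Thus $\Theta_L(0)$ is invariant under adding two rows. By the argument of lemma \ref{uniq}, there is only one normalized invariant vector. Hence $P_L(0)$ is the law of the pattern of a half-slab, and $\Lambda_L(0)$ gives the probability of a pattern whose marked strand ends on the left.

Stopping before the final reflection, we see that $\Theta_{L+1}(0,\hf)$ describes a half-slab whose last row has a free right end. Gluing on the other half, which is independent, gives $T_L$. In the same way, $S_L(0,0)$ is a probability for two half-slabs of widths $L$ and $L+1$.
\end{proof}

\subsection{Conditions on $S_L(w,z)$}

\begin{lemma}\label{cond}
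The scalar products satisfy the following conditions, which determine them uniquely.
\begin{enumerate}
\item[\bf 1.] $S_L$ is symmetric in $z_1,\dots,z_L$, and even in each of them.
\item[\bf 2.] $Z_{L+1}(z,w)S_L(w,z)$ is $1+2w$ times a polynomial of degree at most $L$ in $w^2$.
\item[\bf 3.] $S_L(z_L+1,z)=S_{L-1}\big(-z_L,(z_1,\dots,z_{L-1})\big)$.
\item[\bf 4.] $S_0(w)=\hf+w$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf 1.} For $1\le i<L$, the operators $e_i$ and $\sigma_i$ are self-adjoint for the pairing. So is $e_0$, since on either side it cuts the first line and attaches both ends to the left boundary. When we exchange two neighbouring $z_i$, or negate $z_1$, the two vectors acquire $R$- or $K$-matrices with opposite arguments. These cancel.

{\bf 2.} By lemmas \ref{Z} and \ref{mark}, the product is a polynomial of degree at most $2L+2$ in $w$. The pairing vanishes on the image of $e_{L+1}$, so the last equation of (\ref{kz}) gives
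\begin{align*}
(1+2w)S_L(-w,z)=(1-2w)S_L(w,z).
\end{align*}
Hence the polynomial is $1+2w$ times an even polynomial, whose degree is at most $2L$.

{\bf 3.} At $w=z_L+1$, equation (\ref{thred}) joins the free site to site $L$ of the other vector $\Theta_L(-z)$. That site becomes the free site of a scalar product of size $L-1$, with all rapidities negated. Now apply {\bf 1}.

{\bf 4.} One checks directly that $P_1=1$, $\Lambda_1=\hf+w$ solves (\ref{kz}).

For uniqueness, {\bf 1} and {\bf 3} express the values of $S_L$ at the $2L$ points $w=1\pm z_j$ through $S_{L-1}$. By {\bf 2}, $L+1$ of these suffice.
\end{proof}

\subsection{Determinant expression for $S_L(w,z)$}

For odd functions on the real line, introduce the bilinear form
\begin{align}
M(f,g)=\frac12\int_0^\infty e^{-t}\big(f'+\hf f\big)g\,dt,
\qquad\text{so that}\qquad
M(g,g)=\frac12\int_0^\infty e^{-t}g^2dt.
\label{M}
\end{align}
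On the functions $\varphi_y(t)=\sinh(yt)/y$ it takes the values
\begin{align*}
M(\varphi_x,\varphi_y)=\frac{1+(x^2-y^2)/2}{(1-(x-y)^2)(1-(x+y)^2)}.
\end{align*}
Take generic $z_j\in(-\hf,\hf)$. Let $\cP(z)$ be the span of the $\varphi_{z_j}$, and let $\mathcal M$ be the matrix with entries $M(\varphi_{z_i},\varphi_{z_j})$. It is invertible by (\ref{M}). So there are unique $f,f^*\in\cP(z)$ with
\begin{align}
M(f,g)=g'(0)=M(g,f^*)\qquad\text{for all }g\in\cP(z).
\label{gal}
\end{align}
Writing $\mathbf 1$ for the column of ones, we define
\begin{gather*}
\kappa_L(z)=f'(0)=(f^*)'(0)
=-\det\begin{pmatrix}\mathcal M&\mathbf 1\\ \mathbf 1^{\rm t}&0\end{pmatrix}\Big/\det\mathcal M,
\\
\ve(y)=1-M(f,\varphi_y),\qquad \ve^*(y)=1-M(\varphi_y,f^*).
\end{gather*}
A hat will denote the Laplace transform. The functions $\Phi=1+\hf\hat f$ and $\Phi^*=1-\hf\hat f^*$ are even and rational, and direct integration gives
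\begin{align}
\begin{aligned}
2y\,\ve(y)&=(y+\tfrac32)\Phi(y+1)+(y-\tfrac32)\Phi(y-1),\\
2y\,\ve^*(y)&=(y-\hf)\Phi^*(y+1)+(y+\hf)\Phi^*(y-1).
\end{aligned}
\label{eps}
\end{align}

\begin{lemma}\label{sol}
Let $\Pi(y)=\prod_{j=1}^L(y^2-z_j^2)$. Then
\begin{align}
\ve^*(y)&=(-1)^L\frac{\Pi(y)}{\Pi(y+1)\Pi(y-1)}\,\frac{Z_{L+1}(z,y)}{Z_L(z)},
\label{baker}\\
S_L(w,z)&=\frac{\kappa_{L+1}(z,w)-\kappa_L(z)}{2(1-2w)}.
\label{S}
\end{align}
\end{lemma}

\begin{proof}
Let $Q(y)$ be $2y$ times the right side of (\ref{baker}). It is odd, and $Q(y)=2y+O(1/y)$ at infinity. Its poles $\pm z_j\pm1$ are simple. By lemma \ref{Z}, its residue at $z_j+1$ is $(z_j+\frac32)r_j$, where
\begin{align*}
r_j=(-1)^L\,\frac{Z_{L-1}(z\setminus z_j)}{Z_L(z)}\,
\frac{(\frac14-z_j^2)\,\Pi_j(z_j+1)\Pi_j(z_j-1)}{z_j\,\Pi_j(z_j)}
\end{align*}
and $\Pi_j$ is $\Pi$ without its $j$th factor. Since $r_j$ is odd in $z_j$, the residue at $1-z_j$, and hence at $z_j-1$, is $(z_j-\frac32)r_j$. It follows that $Q$ has the form of the second line of (\ref{eps}), with $1+\sum_j2z_jr_j/(s^2-z_j^2)$ in place of $\Phi^*(s)$. This function comes from an element of $\cP(z)$. The equations $Q(z_j)=0$ say that this element is $f^*$, which proves (\ref{baker}).

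By (\ref{eps}), $\ve^*(y)=1-\kappa_L/(2y^2)+O(y^{-4})$. Together with (\ref{baker}) and lemma \ref{Z}, this shows that $Z_L\kappa_L$ is a symmetric polynomial of degree at most $L$ in each $z_j^2$. Lemma \ref{Z} also shows that the right side of (\ref{baker}) is unchanged when we delete a rapidity $\hf$, or two rapidities which differ by $1$. The same is therefore true of $\kappa_L$.

We can now check that the right side of (\ref{S}) satisfies the conditions of lemma \ref{cond}. Condition {\bf 1} is clear. For {\bf 2}, the product $Z_{L+1}(\kappa_{L+1}-\kappa_L)$ has degree at most $L+1$ in $w^2$, and is divisible by $1-4w^2$. For {\bf 3}, the value at $w=z_L+1$ is $(\kappa_L-\kappa_{L-1})/(2(1+2z_L))$, as required. Condition {\bf 4} follows from $\kappa_0=0$ and $\kappa_1(w)=1-4w^2$.
\end{proof}

\subsection{Evaluation of $T_L$}

By the Schur complement formula, $\kappa_{L+1}(z,w)-\kappa_L(z)$ equals $\ve(w)\ve^*(w)$ divided by a quantity which is $(1-4w^2)^{-1}+O(1)$ as $w\to\hf$. Therefore $S_L(\hf,z)=\ve(\hf)\ve^*(\hf)$. Moreover, $\ve^*(\hf)=(-1)^L$ by (\ref{baker}) and lemma \ref{Z}.

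Now let $z\to0$. Taking divided differences, we see that $\cP(z)$ tends to the space $\cP_L$ of odd polynomials of degree at most $2L-1$. From here on, $f,f^*,\Phi,\Phi^*,\ve,\ve^*$ and $\kappa=\kappa_L$ refer to the problem (\ref{gal}) on $\cP_L$. Lemmas \ref{prob} and \ref{sol} give
\begin{align}
T_L=(-1)^L\ve(\hf),\qquad \ve^*(\hf)=(-1)^L,\qquad 1\le\kappa_L\le2L.
\label{exact}
\end{align}
For example, $T_1=5/9$ and $T_2=259/675$. We put $\Omega=\sqrt{\kappa_L}$. The coupling in the theorem is $x_L=\pi\Omega$.

\section{Flow of the coupling}

Below, integrals in $t$ run over $(0,\infty)$. The letters $c$ and $C$ denote positive constants independent of $L$.

\subsection{Moment identities}

Let $\alpha$ be the coefficient of $t^{2L-1}$ in $f$, and define
\begin{align*}
E=\alpha\,M(f,t^{2L+1}),\qquad m_j=\int t^je^{-t}f^2dt,\qquad h=f'+\hf f.
\end{align*}

\begin{lemma}\label{mom}
We have
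\begin{align*}
m_0=2\kappa,\qquad E=3\kappa+m_1=2\int te^{-t}h^2dt,\qquad
3\kappa\le E\le11\kappa,\qquad m_2\le30\kappa.
\end{align*}
\end{lemma}

\begin{proof}
We use four test functions in (\ref{gal}) and integrate by parts:
\begin{align*}
g&=f:& m_0&=2\kappa,\\
g&=t^2f-\alpha t^{2L+1}:& m_2-m_1&=2E,\\
g&=t^2f''+tf':& m_2-3m_1+m_0&=8\kappa,\\
g&=tf':& \textstyle\int te^{-t}hf'\,dt&=2\kappa.
\end{align*}
In the third line the terms containing $(f')^2$ cancel. The first three lines give $m_2=3m_1+6\kappa$ and $E=3\kappa+m_1$. The fourth, together with $\int te^{-t}hf\,dt=m_1-\kappa$, gives the integral formula for $E$. Finally, $m_1^2\le m_0m_2=6\kappa m_1+12\kappa^2$ implies $m_1\le8\kappa$.
\end{proof}

\subsection{Contour integrals}

\begin{lemma}\label{wh}
As $L\to\infty$,
\begin{align}
T_L=\frac{\sqrt E}{4L}\big(1+O(L^{-1/3})\big),
\qquad
\kappa_{L+1}-\kappa_L=\frac{\sqrt E}{\pi L}\big(1+O(L^{-1/3})\big).
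\label{TE}
\end{align}
In particular, $c\log L\le\Omega\le C\log L$ for $L\geq2$.
\end{lemma}

\begin{proof}
By (\ref{gal}), both $\ve$ and $\ve^*$ vanish to order $2L$ at the origin. Let $d_L$ be the coefficient of $y^{2L}$ in $\ve$. Let $a_L$ and $a_L^*$ be the coefficients of $s^{-2L}$ in $\Phi$ and $\Phi^*$. Then $M(f,t^{2L+1})=-(2L+1)!\,d_L$, and so
\begin{align}
E=-4L(2L+1)a_Ld_L,\qquad \kappa_{L+1}-\kappa_L=-2a^*_{L+1}d_L.
\label{ad}
\end{align}
For the second formula, pair the $f$ of size $L$ with the $f^*$ of size $L+1$, and evaluate the result by each of the two equations (\ref{gal}).

Let $\rho(y)=\Gamma(\frac34+\frac y2)\Gamma(\frac34-\frac y2)$. For an even function $\chi$ with $\chi(y+2)=-\chi(y)$, consider the odd functions
\begin{align*}
I(y)=2y\,\ve(y)\cot^{2L}\!\big(\tfrac{\pi y}2\big)\rho(y)\chi(y),
\qquad
I^*(y)=\frac{2y\,\ve^*(y)}{y^2-\frac14}\cot^{2L}\!\big(\tfrac{\pi y}2\big)\rho(y)\chi(y).
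\end{align*}
The cotangent cancels the poles of $\ve,\ve^*$ at $\pm1$, and its own pole at $0$ is cancelled by their zeros. We use $\chi_1,\chi_2$ in $I$ and $\chi_3$ in $I^*$, where
\begin{align*}
\chi_1=\frac{\cos(\pi y/2)}{\cos(\pi y)\sin^2(\pi y/2)},\qquad
\chi_2=\frac1{\cos(\pi y)\cos(\pi y/2)},\qquad
\chi_3=\frac1{\cos(\pi y/2)}.
\end{align*}
In the strip $|\Re y|\le1$ there are then at most simple poles, at $0,\pm\hf,\pm1$. The residue theorem and oddness give
\begin{align}
\Res_0I+2\Res_{1/2}I+\Res_1I=\frac1\pi\,{\rm P.V.}\!\int_{-\infty}^\infty I(1+ik)\,dk,
\label{res}
\end{align}
and likewise for $I^*$.

Put $y=1+s$ in the integral and insert (\ref{eps}). The function $\chi(1+s)$ is odd, while
\begin{align*}
\frac{\rho(1+s)}{s+\hf}=\hf\,\Gamma(\tfrac14+\tfrac s2)\Gamma(\tfrac14-\tfrac s2)
\end{align*}
is even. Hence the terms containing $\Phi(s)$ or $\Phi^*(s)$ are odd in $s$ and drop out. The remaining terms contain $\Phi(2+ik)$ or $\Phi^*(2+ik)$. These are $O(\Omega)$ by Cauchy--Schwarz, because $M(f,f)=M(f^*,f^*)=\kappa$. By Stirling's formula, the right side of (\ref{res}) is bounded by
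\begin{align*}
C\Omega\int_0^\infty(1+k)^{3/2}e^{-j\pi k}\tanh^{2L-1}\!\big(\tfrac{\pi k}2\big)dk
\le C\delta_j,\qquad \delta_j:=\Omega L^{-j}(\log L)^{3/2}.
\end{align*}
Here $j=2$ for $\chi_1,\chi_2$, and $j=1$ for $\chi_3$. Evaluating the residues with the help of (\ref{exact}), we find
\begin{align*}
(-1)^L(2/\pi)^{2L}d_L&=c_1T_L+O(\delta_2),& c_1&=\frac{\sqrt2\,\pi^{3/2}}{4\,\Gamma(3/4)^2},\\
(-1)^L(\pi/2)^{2L}a_L&=c_2T_L+O(\delta_2),& c_2&=-\frac{8\sqrt{2\pi}}{\Gamma(1/4)^2},\\
(-1)^L(\pi/2)^{2L}a^*_L&=c_3+O(\delta_1),& c_3&=\frac{2\pi\sqrt{2\pi}}{\Gamma(1/4)^2}.
\end{align*}
Note that $c_1c_2=-2$ and $c_1c_3=\pi/2$. So (\ref{ad}) becomes
\begin{align*}
E=8L(2L+1)\big(T_L+O(\delta_2)\big)\big(T_L+O(\delta_2)\big),
\qquad
\kappa_{L+1}-\kappa_L=\tfrac4\pi\big(1+O(\delta_1)\big)\big(T_L+O(\delta_2)\big).
\end{align*}
Since $T_L\ge0$, $E\ge3\Omega^2$ and $\Omega^2\le2L$, these imply (\ref{TE}). By lemma \ref{mom}, the increments of $\Omega$ then lie between $c/L$ and $C/L$ for large $L$.
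\end{proof}

It follows from (\ref{TE}) that
\begin{align}
L(x_{L+1}-x_L)=\sqrt{E/4\kappa}\,\big(1+O(L^{-1/3})\big).
\label{beta}
\end{align}
It remains to compute $E$ in terms of $\kappa$.

\section{Two-loop term}

We will show that $f$ is a multiple of $e^{-t/2}$, corrected by a boundary layer of width $1/\Omega$ at the origin. This layer produces the two-loop term. Throughout, $L$ is large, and {\it negligible} means $O(L^{-N})$ for every $N$. Define
\begin{align*}
U(s)=(s+\hf)\Phi(s)=s+\hf+\hf\hat h(s),\qquad A=U(\tfrac32),\qquad q(t)=2Ae^{-t/2}-f(t).
\end{align*}
Then $2y\,\ve(y)=U(1+y)-U(1-y)$, and
\begin{align}
q'+\hf q=-h,\qquad \hat q(s)=2-2\,\frac{U(s)-A}{s+\hf}.
\label{q}
\end{align}

\subsection{Estimates on $U(s)$}

\begin{lemma}\label{flat}
We have $0<A\le C\Omega$. For $|\xi|\le\hf$ and real $k$,
\begin{align}
|\ve(\xi+ik)|\le C\Omega\exp\Big(-\frac{L\cos\pi\xi}{\cosh\pi k}\Big).
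\label{small}
\end{align}
Put $R=(\log L)/2\pi$ and $D=\{s:\Re s\ge\hf+\Omega^{-2},\ |s-1|\le R/2\}$. Then $|\hat q'(s)|\le C/\Omega$ on $D$.
\end{lemma}

\begin{proof}
For $\Re s\ge\hf$, Cauchy--Schwarz and lemma \ref{mom} give $|\hat f(s)|\le C(m_0+m_2)^{1/2}\le C\Omega$. So $|A|\le C\Omega$, and $|\ve|\le C\Omega$ on the lines $\Re y=\pm\hf$. On these lines $|\tan(\pi y/2)|=1$, and between them $\ve(y)\cot^{2L}(\pi y/2)$ is analytic and bounded. The maximum principle yields (\ref{small}), because $|\tan(\pi(\xi+ik)/2)|^2\le1-\cos\pi\xi/\cosh\pi k$.

Next, suppose that $\Phi(s_0)=0$ for some real $s_0\ge1$. Then $\Phi(s)/(s^2-s_0^2)$ is the Laplace transform of some $g\in\cP_L$, with $g'(0)=1$ and $f=2(g''-s_0^2g)$. Integration by parts gives
\begin{align*}
M(f,g)=\hf-2\int e^{-t}(g')^2dt+\big(\tfrac34-s_0^2\big)\int e^{-t}g^2dt<1,
\end{align*}
contradicting (\ref{gal}). Since $\Phi(\infty)=1$, we conclude that $A>0$.

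For the last claim put $Y(y)=U'(1+y)$. By lemma \ref{mom} and Cauchy--Schwarz, $|\hat h'(s)|\le C\Omega/(2\Re s-1)$. Hence
\begin{align*}
|Y(y)|\le1+\frac{C\Omega}{1+2\Re y}\qquad(\Re y\ge0).
\end{align*}
The sum $Y(y)+Y(-y)$ is the derivative of $2y\,\ve(y)$. By (\ref{small}) and Cauchy's estimates, this sum and its derivative are negligible for $|\Re y|\le\hf-\Omega^{-2}$, $|\Im y|\le R$. For $\Re y>0$ and $|y|\le R/2$, write
\begin{align*}
(y^2+R^2)Y(y)=\frac1{2\pi i}\oint(\zeta^2+R^2)Y(\zeta)\Big(\frac1{\zeta-y}-\frac1{\zeta+y}\Big)d\zeta,
\end{align*}
where the contour bounds the right half of the disc $|\zeta|\le R$. On the arc $|\zeta^2+R^2|=2R\Re\zeta$, so the arc contributes $O(\Omega|y|)$. On the diameter the kernel is even in $\zeta$, so only $Y(\zeta)+Y(-\zeta)$ enters. That contribution consists of Cauchy integrals of a density which is negligible in $C^1$ and vanishes at the endpoints. It is therefore negligible, uniformly in $y$.

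Thus $|Y(y)|\le C(1+|y|)/\Omega$, and the bound extends to $\Re y\ge-\hf+\Omega^{-2}$ by reflection. On the convex set $D$ we obtain $|U'(s)|\le C|s|/\Omega$ and $|U(s)-A|\le C|s|^2/\Omega$. The claim follows by differentiating (\ref{q}).
\end{proof}

\subsection{Size of the boundary layer}

Put $\psi=e^{-t/2}q$ and $N=\int\psi^2dt$. We write $\|u\|^2=\int t\,u^2dt$, and use the inequality
\begin{align}
\int u^2dt=-2\int t\,uu'\,dt\le2\|u\|\,\|u'\|.
\label{hardy}
\end{align}

\begin{lemma}\label{size}
We have $\|\psi\|\le C$, $N\le C\Omega$ and
\begin{align}
E=4\kappa+4\Omega-\hf N+O(1).
\label{EN}
\end{align}
Furthermore, $\pi\Omega=\log L+O(\log\log L)$.
\end{lemma}

\begin{proof}
Let $\xi_0=\hf+\Omega^{-2}$. Applying Plancherel's theorem on vertical lines gives
\begin{align*}
\pi\int te^{-2\xi_0t}q^2dt=\iint_{\Re s>\xi_0}|\hat q'|^2,
\qquad
\iint_{\Re s>1/2}|\hat h'|^2=\frac{\pi E}2,
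\end{align*}
where the double integrals are with respect to area. By lemma \ref{flat}, the region $D$ contributes $O(1)$ to the first one. In the rest of the half-plane $|s+\hf|\ge c(\Omega+\Re s)$, and by (\ref{q}) we have $(s+\hf)\hat q'=-\hat h'-\hat q$. That region therefore contributes at most
\begin{align*}
\frac{CE}{\Omega^2}+CN\int_0^\infty\frac{d\xi}{(\Omega+\xi)^2}\le C+\frac{CN}\Omega.
\end{align*}
This bounds the part of $\|\psi\|^2$ with $t\le\Omega^2$. The part with $t>\Omega^2$ is at most $C\Omega^{-2}(A^2+m_2)\le C$. Hence $\|\psi\|^2\le C+CN/\Omega$.

On the other hand $\psi'=-\psi-e^{-t/2}h$, so (\ref{hardy}) gives $N\le2\|\psi\|(\|\psi\|+C\Omega)$. Together, these two inequalities imply $\|\psi\|\le C$ and $N\le C\Omega$.

Now substitute $f=2Ae^{-t/2}-q$ into $m_0$ and $m_1$. Since $\hat q(\frac32)=2$, we get
\begin{align*}
2\kappa=2A^2-8A+N,\qquad m_1=A^2+4A\,\hat q'(\tfrac32)+\|\psi\|^2=A^2+O(1).
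\end{align*}
As $A>0$, the first equation gives $A=\Omega+O(1)$. Then $E=3\kappa+m_1$ becomes (\ref{EN}). In particular $E/4\kappa=1+O(1/\log L)$, and summing (\ref{beta}) proves the last claim.
\end{proof}

\subsection{Shape of the boundary layer}

\begin{lemma}\label{shape}
We have $E=4\Omega^2+\frac8\pi\Omega+O(\Omega^{4/5})$.
\end{lemma}

\begin{proof}
Let $\lambda=(\log L-2\log\log L)/\pi$, so that $\lambda=\Omega+O(\log\Omega)$ by lemma \ref{size}. With $J_1$ the Bessel function, we compare
\begin{align*}
H_0=\frac{2\lambda J_1(\lambda t)}t,\qquad H_1=e^{-t}h,\qquad H_2=e^{-t/2}h.
\end{align*}
By definition, $\int H_1\sin(kt)\,dt=2k(1-\ve(ik))$. By (\ref{small}), $\ve(ik)$ is negligible for $0\le k\le\lambda$. The formula $J_1(u)=\frac2\pi\int_0^{\pi/2}\sin(u\sin\theta)\sin\theta\,d\theta$ therefore gives
\begin{align*}
\int tH_1H_0\,dt=2\lambda^2+o(1).
\end{align*}
Also $\|H_0\|^2=2\lambda^2$, because $\int_0^\infty J_1(u)^2du/u=\hf$. So $\|H_1-H_0\|^2=\|H_1\|^2-2\lambda^2+o(1)$. Since $H_1=e^{-t/2}H_2$, we also have $\|H_2-H_1\|^2\le\|H_2\|^2-\|H_1\|^2$. Adding these and using lemmas \ref{mom} and \ref{size},
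\begin{align}
\hf\|H_2-H_0\|^2\le\hf E-2\lambda^2+o(1)=O(\Omega\log\Omega).
\label{pyth}
\end{align}

Define
\begin{align*}
\psi_0(t)=\int_t^\infty H_0(\tau)\,d\tau=2\lambda\,\beta(\lambda t),
\qquad
\beta(u)=\int_u^\infty\frac{J_1(v)}v\,dv.
\end{align*}
We have $\beta(u)=O((1+u)^{-3/2})$, so $\|\psi-\psi_0\|\le C$. Moreover $(\psi-\psi_0)'=H_0-H_2-\psi$. From (\ref{hardy}) and (\ref{pyth}) we obtain
\begin{align*}
\int(\psi-\psi_0)^2dt\le C(\Omega\log\Omega)^{1/2}.
\end{align*}

It remains to integrate $\psi_0^2$. The classical integral $\int_0^\infty J_1(u)\cos(ku)\,du/u$ equals $\sqrt{1-k^2}$ for $0\le k\le1$, and vanishes for $k>1$. So the sine transform of $\beta$ is $(1-\sqrt{1-k^2})/k$ on the first range and $1/k$ on the second. By Plancherel's theorem,
\begin{align*}
\int_0^\infty\beta^2du=\frac2\pi\Big(\int_0^1\frac{(1-\sqrt{1-k^2})^2}{k^2}dk+1\Big)=\frac2\pi(\pi-2).
\end{align*}
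Thus $\int\psi_0^2dt=(8-\frac{16}\pi)\lambda$, and the triangle inequality gives
\begin{align*}
N=\Big(8-\frac{16}\pi\Big)\Omega+O\big(\Omega^{3/4}(\log\Omega)^{1/4}\big).
\end{align*}
Substituting this into (\ref{EN}) completes the proof.
\end{proof}

\subsection{Proof of the theorem}

In terms of $x_L=\pi\Omega$, lemma \ref{shape} reads
\begin{align*}
\sqrt{E/4\kappa}=1+\frac1{x_L}+O(x_L^{-6/5}).
\end{align*}
Inserting this into (\ref{TE}) and (\ref{beta}) gives the two formulas (\ref{flow}).

Since $x_L$ is of order $\log L$, the second formula shows that the sequence $x_L-\log x_L-\log L$ has increments $O(L^{-1}(\log L)^{-6/5})$. It therefore converges, with error $O((\log L)^{-1/5})$. Call the limit $C_0-1$. By lemma \ref{size}, $\log x_L=\log\log L+O(\log\log L/\log L)$, and so
\begin{align*}
x_L+1=\log L+\log\log L+C_0+O\big((\log L)^{-1/5}\big).
\end{align*}
The first formula of (\ref{flow}) now gives (\ref{main}). \qed

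\end{document}
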